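# Non-separative exchange rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the Separativity Problem for exchange rings in the negative. Every conical commutative monoid with an order-unit order-embeds in the monoid of finitely generated projective modules of an exchange algebra, over any prescribed field. We also construct simple exchange rings that are directly finite but not stably finite, and simple stably finite exchange rings of every finite stable rank $s\ge2$. The main tool is Schofield's description of the projective modules over a universal localisation of a hereditary ring.

## 1. Introduction

Rings are unital, modules are right modules, and monoids are commutative. We write $V(R)$ for the monoid of isomorphism classes of finitely generated projective $R$-modules.

In a monoid, $a\le b$ means that $a+z=b$ for some $z$. An *order-unit* is an element $u$ such that every element lies below a multiple of $u$. A monoid is *conical* if $a+b=0$ implies $a=b=0$. An *order-embedding* is an injective homomorphism that reflects $\le$.

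A ring $U$ is an *exchange ring* if for each $x\in U$ there is an idempotent $e\in Ux$ with $1-e\in U(1-x)$; see [8]. Examples include von Neumann regular rings, semiperfect rings and C\*-algebras of real rank zero. A ring $U$ is *separative* if
$$2a=a+b=2b\quad\Longrightarrow\quad a=b\qquad(a,b\in V(U)).$$

### Previous work

Ara, Goodearl, O'Meara and Pardo [4] asked whether every exchange ring is separative. They showed that a positive answer would settle several older problems:

- a separative exchange ring has stable rank $1$, $2$ or $\infty$;
- if it is directly finite, then it is stably finite;
- if it is simple and directly finite, then it has stable rank $1$.

The question is known as the Separativity Problem. It is listed as open, both for exchange rings and for regular rings, in [3, Problems 8.4].

For an exchange ring, $V(U)$ is a conical refinement monoid. Wehrung [11] proved that every conical monoid order-embeds in a conical refinement monoid. Simple refinement monoids with elements of every finite stable rank $s\ge 2$ are constructed in [3]. The difficulty has been to obtain such behaviour in exchange rings.

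Bergman [5] and Bergman–Dicks [6] realise every conical monoid with an order-unit by a hereditary algebra, but these algebras are not in general exchange rings. Ara, Bosa and Pardo [2] realise all finitely generated conical refinement monoids by regular rings. Ara, Bosa, Cantier, Pardo and Vilalta [1] have recently extended this to all countable super adaptable monoids. All the monoids realised in [1, 2] are separative.

### Results

**Theorem A.** *Let $F$ be a field and $\Gamma$ a conical monoid with an order-unit $u\neq0$. There are an exchange $F$-algebra $U$ and an order-embedding $\Gamma\to V(U)$ sending $u$ to $[U]$.*

Taking $\Gamma=\langle u\mid 2u=3u\rangle$ gives a non-separative exchange ring. There are also simple examples, and all three consequences of separativity listed above can fail.

**Theorem B.** *Let $F$ be a finite or countable field.*

1. *For every $n\ge1$ there is a countable simple exchange $F$-algebra $U$ such that $M_n(U)$ is directly finite and $U^{n+1}\cong U^{n+2}$. In particular, $M_{n+1}(U)$ is not directly finite.*
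2. *For every integer $s\ge2$ there is a countable simple stably finite exchange $F$-algebra of stable rank exactly $s$.*

*None of these algebras is separative.*

We do not settle the versions of the problem for regular rings or for C\*-algebras.

### Method

Schofield [10] describes the projective modules over a universal localisation of a hereditary ring in terms of the *submodules of the modules that the localisation kills*. We adjoin an exchange idempotent by killing one module whose submodules can be listed. The new projective classes are generated by two types, of degrees $+1$ and $-1$. A class of one type plus a class of the other is an old class.

To prevent old classes from collapsing, a sum of degree zero must not depend on how its terms are paired. We obtain this by working with homomorphisms from $V(R)$ that are constant on polynomial families. The main technical result, Proposition 4.1, shows that this constancy survives localisation. The construction can therefore be iterated.

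## 2. Universal localisation

From now on, "projective" means finitely generated projective, and "hereditary" means left and right hereditary. Over a hereditary ring, finitely presented modules are closed under kernels, images and finitely generated submodules. A map $f:P\to P'$ between projectives gives $P\cong\ker f\oplus\operatorname{im}f$.

Let $T$ be hereditary and let $T\subseteq T'$ be an injective universal localisation. Every finitely presented $T$-module has a projective presentation
$$0\to P_1\xrightarrow{\,j\,}P_0\to X\to0 .$$
Let $\mathcal E$ be the class of those $X$ for which $j\otimes T'$ is invertible. Let $\mathcal F=\mathcal F(T,T')$ be the class of those $X$ for which $j\otimes T'$ is split injective. Equivalently, $X\in\mathcal F$ if $\operatorname{Ext}^1_T(X,Z)=0$ for all $T'$-modules $Z$. We use the following results.

**(L1)** The ring $T'$ is hereditary [6], and $\operatorname{Ext}^1_T=\operatorname{Ext}^1_{T'}$ on $T'$-modules [9, Theorem 4.7]. The universal localisations of a hereditary ring are exactly its homological ring epimorphisms [7, Theorem 6.1]. Hence a universal localisation of $T'$ is also one of $T$.

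**(L2)** [10, Lemmas 4.2 and 4.3, Theorem 4.5] The class $\mathcal F$ is the smallest class that contains $\mathcal E$ and the projectives and is closed under extensions and finitely generated submodules. Via $[X]\mapsto[X\otimes T']$, the monoid $V(T')$ is presented by generators $[X]$, for $X\in\mathcal F$, and the following relations:

- $[X]=[X']+[X'']$ for each exact sequence $0\to X'\to X\to X''\to0$ in $\mathcal F$;
- $[X]=0$ for $X\in\mathcal E$.

**(L3)** [10, Theorems 2.6 and 4.5] Every projective $T'$-module $P$ is a directed union of $T$-submodules $X\in\mathcal F$ for which $X\otimes T'\to P$ is an isomorphism.

**(L4)** [10, Theorems 2.3 and 2.5] Let $\mathcal S$ be a set of finitely presented $T$-modules. Suppose that $\operatorname{Hom}(S,T)=0$ and $\operatorname{End}(S)$ is a division ring for each $S\in\mathcal S$, and that $\operatorname{Hom}(S,S')=0$ for distinct $S,S'\in\mathcal S$. Then inverting presentations of the members of $\mathcal S$ gives an injective universal localisation, whose class $\mathcal E$ is the extension closure of $\mathcal S$.

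**Lemma 2.1.** *Let $T\subseteq T'\subseteq T''$ be injective universal localisations, with $T$ hereditary.*

*(a) If $X\in\mathcal F(T,T'')$, then $X\otimes T'\in\mathcal F(T',T'')$. If moreover $X\otimes T'$ is projective, then $X\in\mathcal F(T,T')$.*

*(b) If $G\in\mathcal F(T',T'')$, then every finitely presented $T$-submodule $X$ of $G$ lies in $\mathcal F(T,T'')$.*

*Proof.* (a) Let $j$ be a presentation of $X$. Since $j\otimes T''$ is injective and $T'\subseteq T''$, the map $j\otimes T'$ is injective. It is therefore a presentation of $X\otimes T'$, and it splits if that module is projective.

(b) For a $T''$-module $Z$, the group $\operatorname{Ext}^1_T(X,Z)$ is a quotient of $\operatorname{Ext}^1_T(G,Z)=\operatorname{Ext}^1_{T'}(G,Z)=0$. ∎

## 3. Families and weights

Fix an uncountable algebraically closed field $k$. A $k$-algebra $R$ is *admissible* if it has countable dimension and is given as an injective universal localisation $A\subseteq R$, where $A$ is the path algebra of a finite acyclic quiver. Admissible algebras are hereditary.

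A *polynomial map* between $R$-modules is a collection of homomorphisms $j(c)=\sum_{i=0}^m c^ij_i$, for $c\in k$. A *family* is a collection of projectives
$$P_c=\operatorname{coker}\bigl(j(c):P''\to P'\bigr)\qquad(c\in k),$$
where $P',P''$ are projective, $j$ is polynomial, and every $j(c)$ is split injective. Maps $a(c):Q\to P_c$ are called *polynomial* if they are induced by a polynomial map $Q\to P'$.

**Definition.** A *weight* on $R$ is a homomorphism $v:V(R)\to N$ to a conical monoid such that

- $v(P)\ne0$ whenever $P\ne0$;
- $v(P_c)$ is independent of $c$ for every family $(P_c)$.

**Lemma 3.1.** *Let $v$ be a weight, $(P_c)$ a family and $Q$ a projective. Suppose that maps $f_c:P_c\to Q$ have a polynomial section $a(c)$. Then $v(\ker f_c)$ is independent of $c$.*

*Proof.* We have $\ker f_c\cong\operatorname{coker}a(c)$. If $\tilde a$ is a polynomial lift of $a$, this is the cokernel of the split injection $(j(c),\tilde a(c)):P''\oplus Q\to P'$. ∎

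Families can be described by finite-dimensional data. A *lattice for $A\subseteq R$* is an $A[\lambda]$-module $L$, free of finite rank over $k[\lambda]$, whose fibres $L_c=L/(\lambda-c)L$ all lie in $\mathcal F(A,R)$.

**Lemma 3.2.** *(a) If $L$ is a lattice, then $(L_c\otimes_AR)$ is a family. An $A$-linear map $Y_0\to L$, with $Y_0$ projective, induces polynomial maps $Y_0\otimes R\to L_c\otimes R$.*

*(b) For every family $(P_c)$ there is a lattice $L$ with $L_c\otimes_A R\cong P_c$ for all $c$.*

*Proof.* (a) Choose $k[\lambda]$-bases of the vertex spaces of $L$. The standard resolution of a quiver representation then has the form
$$0\to P''[\lambda]\to P'[\lambda]\to L\to0,$$
with $P',P''$ projective over $A$. It specialises to a presentation of each $L_c$, which becomes split injective over $R$. A map $Y_0\to L$ lifts to $P'[\lambda]$.

(b) After adding an identity map to $j$, we may assume that $j(c):R^n\to P'$. By (L3), there is an $A$-submodule $X\subseteq P'$ in $\mathcal F(A,R)$ that contains every $j_i(A^n)$ and satisfies $X\otimes R=P'$. Put
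$$L=\operatorname{coker}\bigl(j(\lambda):A^n[\lambda]\to X[\lambda]\bigr).$$
Each specialisation $A^n\to X$ is injective. Thus the fibres of $L$ have constant dimension, and $L$ is free over $k[\lambda]$. Clearly $L_c\otimes R\cong P_c$.

For an $R$-module $Z$, the map $\operatorname{Hom}_A(X,Z)\to\operatorname{Hom}_A(A^n,Z)$ is onto, because $j(c)$ splits over $R$. Also $\operatorname{Ext}^1_A(X,Z)=0$. Hence $\operatorname{Ext}^1_A(L_c,Z)=0$. ∎

## 4. Extending a weight

Let $A\subseteq R$ be admissible, with a weight $v:V(R)\to N$. Let $Y=Y_0\otimes_AR$, with $Y_0$ projective over $A$, and let $r\ge1$. Put
$$A^+=\begin{pmatrix}k^r&Y_0^r\\0&A\end{pmatrix}\subseteq R^+=\begin{pmatrix}k^r&Y^r\\0&R\end{pmatrix},$$
where $k^r$ is a product of copies of $k$.

An $R^+$-module is a tuple $(M;D_1,\dots,D_r)$ consisting of an $R$-module $M$, vector spaces $D_i$, and linear maps $D_i\to\operatorname{Hom}_R(Y,M)$. When $D_i=k$, the image of $1$ is called the $i$-th *structure map*. We identify an $R$-module $M$ with $(M;0,\dots,0)$. As a right module,
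$$R^+=\Pi_1\oplus\dots\oplus\Pi_r\oplus R .$$
Here $\Pi_i$ has $M=Y$ and $D_i=k$, with structure map $1_Y$, and its other spaces are zero.

The algebra $A^+$ is the path algebra of an acyclic quiver with $r$ new vertices. Its modules have the same description, and the $R^+$-modules form the full subcategory of those for which $M$ is an $R$-module. Thus $R^+$ is the universal localisation of $A^+$ at the maps defining $R$, and
$$(M;D_1,\dots,D_r)\otimes_{A^+}R^+=(M\otimes_AR;D_1,\dots,D_r).$$

Let $\mathcal S$ be a nonempty finite set of $R^+$-modules satisfying the hypotheses of (L4). Assume that each has the form
$$S=(P_S;k,\dots,k),$$
where $P_S$ is projective and the structure maps together give a surjection $Y^r\to P_S$. Let $R'$ be the localisation of $R^+$ given by (L4). It has countable dimension, so $A^+\subseteq R'$ is admissible by (L1).

Put $\mathcal G=\mathcal S\cup\{R\}$. Let $N'$ be a conical monoid containing $N$. Suppose that each finitely generated submodule $X$ of a member of $\mathcal G$ is assigned an element $\theta(X)\in N'$, subject to three conditions.

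**(E1)** If $X$ is an $R$-module, then $\theta(X)=v(X)$. Moreover, $\theta(X)=0$ exactly when $X=0$ or $X\in\mathcal S$.

**(E2)** For $G,G'\in\mathcal G$ and every finitely generated $X\subseteq G\oplus G'$,
$$\theta(\operatorname{pr}_GX)+\theta(X\cap G')=\theta(\operatorname{pr}_{G'}X)+\theta(X\cap G).$$

**(E3)** Fix $S\in\mathcal S$ and subspaces $D_i\subseteq k$. Let $X_c=(P_c;D_1,\dots,D_r)$, where $(P_c)$ is a family and the structure maps are polynomial. Let $f_c:X_c\to S$ be homomorphisms that are the inclusion on each $D_i$. Then $v(\ker f_c)+\theta(f_cX_c)$ is independent of $c$.

Given (E1), some cases are automatic. Condition (E2) holds if $X$ is an $R$-module, since both sides equal $v(X)$. It also holds if $X=(X\cap G)\oplus(X\cap G')$.

Condition (E3) holds if all $D_i=0$, since the expression equals $v(P_c)$. It also holds if all $D_i=k$. Indeed, $f_c$ is then onto. Composing a fixed section of $Y^r\to P_S$ with the structure maps of $X_c$ gives a polynomial section of $P_c\to P_S$, and Lemma 3.1 applies.

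**Proposition 4.1.** *Under (E1)–(E3), there is a weight $v':V(R')\to N'$ with $v'(P\otimes_{R^+}R')=v(P)$ for every projective $R$-module $P$.*

*Proof.* **Step 1: construction of $v'$.** A *chain* for a finitely presented $R^+$-module $X$ is a filtration
$$X=X_0\supseteq X_1\supseteq\dots\supseteq X_m=0$$
together with maps $f_i:X_{i-1}\to G_i$, where $G_i\in\mathcal G$ and $\ker f_i=X_i$. Its value is
$$\Theta_f(X)=\sum_i\theta(f_iX_{i-1}).$$

Chains restrict to finitely generated submodules and concatenate along extensions. The members of $\mathcal G$ have chains, and hence so do projective $R$-modules. So does $\Pi_i$, since the kernel of its natural map to any $S\in\mathcal S$ is a projective $R$-module. By (L2) and (L4), the modules having a chain are exactly those in $\mathcal F(R^+,R')$.

We claim that two chains $f,g$ for $X$ have the same value. We use induction on the sum of their lengths. If either length is zero, then $X=0$ and there is nothing to prove. Otherwise put $K=\ker f_1$ and $K'=\ker g_1$. Let $f^-,g^-$ denote the chains with their first steps removed. By induction $\Theta_{f^-}(K)=\Theta_g(K)$, so
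$$\Theta_f(X)=\theta(f_1X)+\theta(g_1K)+\Theta_{g^-}(K\cap K').$$
Similarly,
$$\Theta_g(X)=\theta(g_1X)+\theta(f_1K')+\Theta_{f^-}(K\cap K').$$
The last terms agree by induction. The sums of the first two terms agree by (E2), applied to the image of $(f_1,g_1)$. This proves the claim.

The common value is additive on exact sequences in $\mathcal F(R^+,R')$ and vanishes on the extension closure of $\mathcal S$. By (L2) it defines a homomorphism $v':V(R')\to N'$, which agrees with $v$ on projective $R$-modules. If $v'(X\otimes R')=0$, then by (E1) every factor of a chain for $X$ is zero or in $\mathcal S$. In that case $X\otimes R'=0$.

It remains to prove constancy on families. For $X\in\mathcal F(A^+,R')$ put $w(X)=v'(X\otimes_{A^+}R')$. This function is additive on exact sequences. By Lemma 3.2(b), it suffices to show that $w(L_c)$ is constant for every lattice $L$ for $A^+\subseteq R'$. We use induction on the rank of $L$.

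**Step 2: lattices whose components $D_i$ vanish.** By Lemma 2.1(a), $L_c\otimes R^+=L_c\otimes_AR$ has a chain. Its factors are projective $R$-modules, so $L_c\otimes_AR$ is projective. By the same lemma, $L$ is a lattice for $A\subseteq R$. Hence $w(L_c)=v(L_c\otimes_AR)$ is constant.

**Step 3: splitting up a general lattice.** Suppose that some component $D_i$ of $L$ is nonzero. Then each $L_c\otimes R^+$ is nonzero and has a chain. So each $L_c$ has a nonzero $A^+$-linear map to a member of $\mathcal G$.

Each member of $\mathcal G$ is the union of a countable chain of finite-dimensional $A^+$-submodules. Since $k$ is uncountable, one such submodule $G_0\subseteq G$ satisfies $\operatorname{Hom}(L_c,G_0)\ne0$ for infinitely many $c$. These Hom-spaces are the solution spaces of a finite linear system with coefficients polynomial in $c$. The system therefore has a nonzero solution over $k(\lambda)$. Clearing denominators gives a nonzero $A^+[\lambda]$-linear map
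$$\varphi:L\to G_0[\lambda].$$

Let $K=\ker\varphi$. Let $I$ be the saturation of $\varphi L$ in $G_0[\lambda]$, that is, the set of elements having a nonzero $k[\lambda]$-multiplier that sends them into $\varphi L$. Then $K_c\subseteq L_c$ and $I_c\subseteq G$. By (L2) and Lemma 2.1(b), both $K$ and $I$ are lattices. By induction, $w(K_c)$ is constant.

We show that $w(I_c)$ is constant too. If $G=R$, use Step 2. Suppose that $G=S\in\mathcal S$. By saturation, each component $D_i$ of $I$ is $0$ or $k[\lambda]$. The $A$-component of $I$ has fibres contained in $P_S$, so it is a lattice for $A\subseteq R$ by (L2) and (L3). By Lemma 3.2(a), the induced maps
$$f_c:X_c=I_c\otimes R^+\to S$$
satisfy the hypotheses of (E3). Thus $w(I_c)=v(\ker f_c)+\theta(f_cX_c)$ is constant.

**Step 4: special fibres.** We finish by proving that
$$w(L_c)=w(K_c)+w(I_c)\tag{1}$$
for every $c$, including those at which $\varphi$ drops rank. We use the Jantzen-type filtration by order of vanishing.

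Fix $c$ and put $t=\lambda-c$. For $i\ge0$, let $W^{(i)}\subseteq L_c\oplus I_c$ be the submodule
$$W^{(i)}=\bigl\{\bigl(\,\overline y,\ \overline{t^{-i}\varphi(y)}\,\bigr):y\in L,\ \varphi(y)\in t^iI\bigr\}.$$
Let $K^{(i)}\subseteq L_c$ and $I^{(i)}\subseteq I_c$ be its two projections, and put $I^{(-1)}=0$. The first coordinate vanishes exactly when $y\in tL$. The second vanishes exactly when $\varphi(y)\in t^{i+1}I$. This gives exact sequences
$$0\to I^{(i-1)}\to W^{(i)}\to K^{(i)}\to0,\qquad 0\to K^{(i+1)}\to W^{(i)}\to I^{(i)}\to0 .$$
All their terms are submodules of $L_c\oplus I_c$, so they lie in $\mathcal F(A^+,R')$. Therefore
$$w(K^{(i)})+w(I^{(i-1)})=w(K^{(i+1)})+w(I^{(i)}).$$
For $i=0$ the left side is $w(L_c)$. The Smith normal form of $\varphi:L\to I$ over $k[\lambda]$ shows that $K^{(i)}=K_c$ and $I^{(i)}=I_c$ for large $i$. These equalities form a single string and give (1), with no cancellation in $N'$. ∎

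## 5. Adjoining an isomorphism

The first application is a version, for weights, of Bergman's universal adjunction of an isomorphism [5].

**Proposition 5.1.** *Let $v:V(R)\to N$ be a weight, and let $P,Q$ be nonzero projectives with $v(P)=v(Q)$. There is an extension $(R',v')$ as in Proposition 4.1, with $N'=N$, in which $P$ and $Q$ become isomorphic.*

*Proof.* Take $r=1$ and a free module $Y=P\oplus Q\oplus C$. Put
$$S_1=\Pi_1/P=(Y/P;k),\qquad S_2=\Pi_1/Q=(Y/Q;k).$$
A homomorphism out of either module is determined by its effect on $D_1=k$. It follows that $\operatorname{End}(S_i)=k$ and $\operatorname{Hom}(S_i,R)=0$. The structure map of $S_1$ kills $P$, while those of $\Pi_1$ and $S_2$ do not. Hence $\operatorname{Hom}(S_1,\Pi_1)=\operatorname{Hom}(S_1,S_2)=0$, and similarly for $S_2$. So (L4) applies to $\mathcal S=\{S_1,S_2\}$. Over $R'$, both $P$ and $Q$ become isomorphic to $\Pi_1$.

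Every proper submodule of $S_i$ is an $R$-module. Thus (E1) defines $\theta$, and (E3) is automatic.

For (E2), let $X=(M;D)\subseteq G\oplus G'$. The automatic cases cover $D=0$ and all cases in which $X$ contains $G$ or $G'$. We may therefore assume that $D$ is a line projecting nontrivially to both summands. Let $a:Y\to M$ be the map attached to a basis vector of $D$.

The projection of $X$ to a summand $S_1$ is onto, and it maps $a(Q\oplus C)$ isomorphically to $Y/P$. The corresponding side of (E2) is $v(M/a(Q\oplus C))$. For a summand $S_2$ it is $v(M/a(P\oplus C))$. So the two sides agree if $G=G'$.

If $G\neq G'$, the composite $Y\to M\subseteq Y/P\oplus Y/Q$ is split injective, and hence so is $a$. The two sides are then $v(P)+v(M/aY)$ and $v(Q)+v(M/aY)$, which are equal. ∎

## 6. Adjoining an exchange idempotent

**Proposition 6.1.** *Let $v:V(R)\to N$ be a weight. Let $Q$ be induced from a projective $A$-module, and let $x\in\operatorname{End}_R(Q)$ satisfy $x^2\ne x$. There is an extension $(R',v')$ as in Proposition 4.1 such that*

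- *$N\to N'$ is an order-embedding;*
- *the ring $H=\operatorname{End}_{R'}(Q\otimes R')$ contains an idempotent $e\in Hx$ with $1-e\in H(1-x)$.*

If $x^2=x$, no extension is needed, since $e=x$ works. The proof occupies §§6.1–6.3.

### 6.1 The localisation

Put $x_1=x$, $x_2=1-x$ and $J_i=x_iQ$. Then
$$J_1+J_2=Q,\qquad J_1\cap J_2\supseteq x_1x_2Q\ne0 .$$
Take $r=2$, $Y=Q$ and $\mathcal S=\{E\}$, where $E=(Q;k,k)$ has structure maps $x_1,x_2$.

We check the hypotheses of (L4).

- An endomorphism of $E$ consists of $g\in\operatorname{End}(Q)$ and scalars $\alpha_i$ with $gx_i=\alpha_ix_i$. Then $(\alpha_1-\alpha_2)x_1x_2=0$, so $g=\alpha_1=\alpha_2$. Thus $\operatorname{End}(E)=k$.
- A map $E\to R$ kills $J_1+J_2$, so it is zero.
- A map $E\to\Pi_1$ consists of $g\in\operatorname{End}(Q)$ and a scalar $\alpha$ with $gx_1=\alpha1_Q$ and $gx_2=0$. Then $g=\alpha$ and $\alpha x_2=0$, so the map is zero. The same argument applies to $\Pi_2$.

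Let $\iota_i:Q\to\Pi_i$ be the inclusion. The module $E$ has the presentation
$$0\to Q\xrightarrow{(\iota_1x_2,\,-\iota_2x_1)}\Pi_1\oplus\Pi_2\to E\to0 .$$
Indeed, if $x_1q_1+x_2q_2=0$, then $(q_1,q_2)=(x_2q,-x_1q)$ for the unique element $q=q_1-q_2$.

Over $R'$ the first map has an inverse $(g_1,g_2)$. The resulting complementary idempotents of $H$ are
$$e=-g_2\iota_2x\in Hx,\qquad 1-e=g_1\iota_1(1-x)\in H(1-x).$$

### 6.2 The monoid $N'$

The finitely generated submodules of $E$ are

- the module $E$ itself;
- the $R$-modules $M\subseteq Q$;
- the modules $(M;k,0)$ with $J_1\subseteq M\subseteq Q$;
- the modules $(M;0,k)$ with $J_2\subseteq M\subseteq Q$.

Here $M$ is finitely generated. For the last two types introduce symbols $\langle M\rangle_1$ and $\langle M\rangle_2$, of degrees $+1$ and $-1$. Let $\Lambda$ be the direct sum of $N$, placed in degree zero, and the free monoid on these symbols.

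**Lemma 6.2.** *Let $M\supseteq J_1\oplus J_1$ and $M'\supseteq J_2\oplus J_2$ be finitely generated submodules of $Q^2$. Then $v(M\cap\gamma M')$ is independent of $\gamma\in SL_2(k)$.*

*Proof.* Since $\gamma$ is a product of elementary matrices, there is $\gamma(\lambda)\in SL_2(k[\lambda])$ with $\gamma(0)=1$ and $\gamma(1)=\gamma$. The map
$$M\oplus M'\to Q^2,\qquad(m,m')\mapsto m+\gamma(c)m',$$
has kernel isomorphic to $M\cap\gamma(c)M'$. It has the polynomial section $q\mapsto(x_1q,\gamma(c)^{-1}x_2q)$. Apply Lemma 3.1. ∎

On the degree zero part of $\Lambda$ define
$$\operatorname{val}\Bigl(n+\sum_{i=1}^d\langle M_i\rangle_1+\sum_{i=1}^d\langle M_i'\rangle_2\Bigr)=n+\sum_{i=1}^dv(M_i\cap M_i')\in N.$$
Apply Lemma 6.2 to $M_1\oplus M_2$, $M_1'\oplus M_2'$ and $\gamma=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. It shows that transposing two of the $M_i'$ does not change the sum. Hence $\operatorname{val}$ is well defined, and it is additive.

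Write $\ell\equiv\ell'$ if $\ell$ and $\ell'$ have the same degree $d$ and
$$\operatorname{val}(\ell+m)=\operatorname{val}(\ell'+m)\quad\text{for all $m\in\Lambda$ of degree $-d$.}$$
This is a congruence. Put $N'=\Lambda/{\equiv}$.

For $d\ge0$ it suffices to test with sums of exactly $d$ symbols of type 2. Indeed, every element of degree $-d$ is such a sum plus an element of degree zero. In particular, $\operatorname{val}$ identifies the degree zero part of $N'$ with $N$.

If $a+z=b$ in $N'$ with $a,b\in N$, then $z$ has degree zero, so $z\in N$. Thus $N\to N'$ is an order-embedding. (Compare the unitary embeddings of [11].) The monoid $N'$ is conical, because $N$ is conical and every $v(M_i\cap M_i')$ is nonzero.

Define
$$\theta(E)=0,\quad\theta(M)=v(M),\quad\theta(M;k,0)=\langle M\rangle_1,\quad\theta(M;0,k)=\langle M\rangle_2,$$
and let $\theta=v$ on submodules of $R$. Then (E1) holds.

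### 6.3 Verification of (E2) and (E3)

The construction is symmetric in the indices 1 and 2, and we use this freely.

Let $X=(P;k,0)$, with $P$ projective and structure map $a$. Let $f:X\to E$ be the identity on $k$, so that $fa=x_1$. For a symbol $\langle M'\rangle_2$, put $W=\{p\in P:fp\in M'\}$. Then
$$\operatorname{val}\bigl(v(\ker f)+\langle fP\rangle_1+\langle M'\rangle_2\bigr)=v(\ker f)+v(fP\cap M')=v(W).\tag{2}$$
The module $W$ is isomorphic to the kernel of the map $P\oplus M'\to Q$, $(p,m)\mapsto fp+m$. This map has the section $(a,x_2)$. Hence
$$W\cong\operatorname{coker}\bigl((a,x_2):Q\to P\oplus M'\bigr).\tag{3}$$
If $P$ varies in a family and $a$ is polynomial, this section is polynomial. So (2) and Lemma 3.1 prove the remaining cases of (E3).

**Submodules of $E\oplus P$, for $P$ a projective $R$-module.** We prove the identity in (E2) for all such $P$, reading $\theta$ as $v$ on submodules of $P$. If $D_1=D_2=k$, then $X\supseteq E$. So, apart from the automatic cases, we may assume that $X=(M;k,0)$, where $J_1\oplus0\subseteq M\subseteq Q\oplus P$.

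Test both sides with $\langle M'\rangle_2$, and put $W=M\cap(M'\oplus P)$. By (2), the side obtained by projecting to $E$ gives $v(W)$. The other side gives
$$v(\operatorname{pr}_PM)+v\bigl((M\cap Q)\cap M'\bigr).$$
The projection $W\to\operatorname{pr}_PM$ has kernel $(M\cap Q)\cap M'$. It is onto, because $(q,p)\in M$ implies $(x_2q,p)=(q,p)-(x_1q,0)\in W$. So the second side also gives $v(W)$.

**Submodules of $E\oplus E=E\otimes_kk^2$.** Let $X=(M;D_1,D_2)$, with $D_i\subseteq k^2$. A nonzero functional $\psi$ on $k^2$ induces a map $E\otimes k^2\to E$. Its kernel is identified with $E$ up to a scalar, and scalars preserve submodules. We may therefore define
$$\sigma(\psi)=\theta(\psi X)+\theta(X\cap\ker\psi).$$
This is unchanged when $\psi$ is rescaled. We show that it is independent of $\psi$. This assertion implies (E2) and allows us to choose the basis $e_1,e_2$ of $k^2$. Up to symmetry there are five cases.

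*Case 1: $D_1=D_2=0$.* Then $\sigma(\psi)=v(M)$.

*Case 2: $D_1\cap D_2\ne0$.* Choose $e_1$ in the intersection. Then $X=E\oplus X_0$ for some $X_0\subseteq E$. If $\psi(e_1)=0$, the image is $X_0$ and the kernel is $E$. Otherwise the image is $E$ and the kernel is identified with $X_0$. In both cases $\sigma(\psi)=\theta(X_0)$.

*Case 3: $D_1=ke_1$ and $D_2=0$.* By (2) and (3), $\sigma(\psi)$ is the same for all $\psi$ with $\psi(e_1)=1$. Up to a scalar, the only other functional is $\operatorname{pr}_2$. Since $X\subseteq E\oplus Q$, the calculation above gives $\sigma(\operatorname{pr}_1)=\sigma(\operatorname{pr}_2)$.

*Case 4: $D_1=k^2$ and $D_2=0$.* Choose $\gamma\in SL_2(k)$ with $\psi\gamma=\operatorname{pr}_2$. Put
$$M_1=\{q:(q,0)\in\gamma^{-1}M\},\qquad M_2=\operatorname{pr}_2(\gamma^{-1}M).$$
Then $\sigma(\psi)=\langle M_1\rangle_1+\langle M_2\rangle_1$. Test this with $\langle M_1'\rangle_2+\langle M_2'\rangle_2$. The second projection gives an exact sequence
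$$0\to M_1\cap M_1'\to\gamma^{-1}M\cap(M_1'\oplus M_2')\to M_2\cap M_2'\to0 .$$
Surjectivity follows as before, by replacing $(q_1,q_2)$ with $(x_2q_1,q_2)$. The test value is therefore $v(M\cap\gamma(M_1'\oplus M_2'))$. By Lemma 6.2 it is independent of $\gamma$, and hence of $\psi$.

*Case 5: $D_1=ke_1$ and $D_2=ke_2$.* Here $M\supseteq J_1\oplus J_2$. By symmetry, it suffices to prove that $\sigma(\psi)=\sigma(\operatorname{pr}_2)$ whenever $\psi(e_1)$ and $\psi(e_2)$ are both nonzero. Rescale the basis so that $\psi(q_1,q_2)=q_1+q_2$. Put $M_1=\{q:(q,0)\in M\}$ and $M_2=\operatorname{pr}_2M$. Then
$$\sigma(\operatorname{pr}_2)=\langle M_1\rangle_1+\langle M_2\rangle_2=v(M_1\cap M_2),\qquad\sigma(\psi)=v(\ker\psi|_M).$$
Choose a section $m\mapsto(hm,m)$ of $M\to M_2$. Since $0\oplus J_2\subseteq M$, we have $hJ_2\subseteq M_1$. The maps
$$\psi_c:M_1\oplus M_2\to Q,\qquad(m_1,m_2)\mapsto m_1+c\,hm_2+m_2,$$
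therefore have the polynomial section
$$q\mapsto(x_1q-c\,hx_2q,\ x_2q).$$
Now $\ker\psi_0\cong M_1\cap M_2$ and $\ker\psi_1\cong\ker\psi|_M$. Lemma 3.1 gives the required equality.

This proves (E2), and Proposition 6.1 follows from Proposition 4.1. ∎

### 6.4 Two properties preserved by the construction

An element of a monoid has *finite length* if there is a bound on the number of terms in its decompositions into nonzero summands. A *gauge* on $N$ is a homomorphism $\rho:N\to\mathbb R$ with $\inf_{y\ne0}\rho(y)>0$.

**Lemma 6.3.** *Let $N\subseteq N'$ be as in §6.2.*

*(a) An element of finite length in $N$ has finite length in $N'$.*

*(b) Every gauge on $N$ extends to a gauge on $N'$.*

*Proof.* (a) Suppose that $a\in N$ is a sum of $p$ nonzero elements of $N'$. Choose representatives in $\Lambda$. Their sum has degree zero and consists of at least $p$ terms, each a symbol or a nonzero element of $N$. Applying $\operatorname{val}$ writes $a$ as a sum of at least $p/2$ nonzero elements of $N$.

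(b) Let $\delta=\inf_{y\ne0}\rho(y)$. Let $t_i$ be the infimum of $\rho v(M)$ over all symbols $\langle M\rangle_i$. For symbols of opposite types we have $M\oplus M'\cong Q\oplus(M\cap M')$. Hence $t_1+t_2\ge\rho v(Q)+\delta$. Choose real numbers $s_i\le t_i-\delta/2$ with $s_1+s_2=\rho v(Q)$, and extend $\rho$ to $\Lambda$ by
$$\rho\langle M\rangle_i=\rho v(M)-s_i\ \ge\ \delta/2 .$$
In degree zero this extension equals $\rho\circ\operatorname{val}$. It therefore respects $\equiv$ and defines a gauge on $N'$. ∎

## 7. Proofs of the theorems

Let $F$ be a finite or countable field, and choose $k\supseteq F$. A *stage* consists of

- an admissible algebra $A\subseteq R$ with a weight $v:V(R)\to N$;
- a nonzero module $Q$ induced from a projective $A$-module;
- a countable $F$-subalgebra of $\operatorname{End}_R(Q)$.

We pass from one stage to the next by Proposition 5.1, Proposition 6.1, or one of two elementary operations:

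- replace $A\subseteq R$ by $A\times k\subseteq R\times k$, giving the new indecomposable projective any nonzero weight in $N$;
- compose $v$ with a homomorphism to a conical monoid that sends nonzero elements to nonzero elements.

Each operation gives a faithful $k$-linear functor on projectives, compatible with the weights. The image of $Q$ is again induced from the path algebra. We keep the same names for modules and their images. At each step we enlarge the countable subalgebra by finitely many elements, which witness the exchange idempotent or the isomorphisms between summands of powers of $Q$ that we require.

A sequence of stages gives algebras $U_0\subseteq U_1\subseteq\cdots$ and compatible homomorphisms $V(U_m)\to N_m$. For $U=\bigcup U_m$ we have $V(U)=\varinjlim V(U_m)$.

Each $U_m$ will present countably many tasks. We use a diagonal enumeration, so that every task is eventually performed. The tasks always include providing an exchange idempotent for each $x\in U_m$, by Proposition 6.1. Thus **$U$ is an exchange ring**.

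### Proof of Theorem A

First suppose that $F$ is at most countable and $\Gamma$ is finitely generated. By Rédei's theorem, $\Gamma$ has a finite presentation on nonzero generators $g_1,\dots,g_p$. Since $\Gamma$ is conical, both sides of every nontrivial relation are nonempty words.

Start with $R=k^p$ and the natural map $v:V(R)=\mathbb N^p\to\Gamma$. This is a weight, since dimension vectors are constant in families. Let $Q$ correspond to a word representing $u$. Apply Proposition 5.1 once for each relation. We obtain an admissible algebra $R_0$ and homomorphisms
$$\Gamma\to V(R_0)\xrightarrow{\,v\,}\Gamma$$
whose composite is the identity.

Since $u$ is an order-unit, the projectives representing the $g_i$ are summands of powers of $Q$. Choose $U_0$ to contain the entries of the corresponding idempotent matrices and of matrices witnessing the relations, including the expression for $Q$. This gives $\phi:\Gamma\to V(U_0)$ with $\phi(u)=[U_0]$, such that the composite with $V(U_0)\to N_0=\Gamma$ is the identity.

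Now perform only the exchange tasks. Every map $N_m\to N_{m+1}$ is an order-embedding. Hence so is the composite
$$\Gamma\to V(U)\to\varinjlim N_m .$$
It follows that $\Gamma\to V(U)$ is an order-embedding.

For general $\Gamma$ and $F$, consider pairs $i=(\Gamma_i,F_i)$. Here $F_i$ is an at most countable subfield of $F$, and $\Gamma_i$ is a finitely generated submonoid of $\Gamma$ having $u$ as an order-unit. These pairs form a directed set and exhaust $\Gamma$ and $F$. For each pair choose an exchange $F_i$-algebra $U^{(i)}$ and an order-embedding $\phi_i$ as above.

Let $U$ be the ultraproduct of the $U^{(i)}$ along an ultrafilter containing all final segments. It is an exchange $F$-algebra. If $a\le tu$ in $\Gamma$, then for almost all $i$ the class $\phi_i(a)$ is represented by a $t\times t$ idempotent matrix. These matrices define a class $\phi(a)\in V(U)$. Equivalence and subequivalence of idempotent matrices of fixed sizes are first-order conditions. By Łoś's theorem, $\phi$ is a well-defined order-embedding with $\phi(u)=[U]$. ∎

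### Proof of Theorem B

In both parts we arrange that every nonzero idempotent of $U$ generates $U$ as an ideal. We first explain why this suffices for simplicity.

If $y\notin\operatorname{rad}U$, choose $x\in Uy$ such that $1-x$ is not left invertible. An exchange idempotent for $x$ is then nonzero and lies in $Uy$. Thus $U/\operatorname{rad}U$ is a simple exchange ring.

Matrix rings over exchange rings are exchange rings, and idempotents lift modulo their ideals [8]. Consequently $V(U)\cong V(U/\operatorname{rad}U)$. Direct finiteness of matrix rings is determined by this monoid and the class $u=[U]$. So is the stable rank: by [4, Theorem 3.2], an exchange ring has stable rank at most $t$ if and only if, in $V(U)$,
$$tu+y=u+z\quad\Longrightarrow\quad\text{there is $d$ with $tu=u+d$ and $d+y=z$.}\tag{4}$$
We may therefore verify the remaining properties for $U$ and then pass to $U/\operatorname{rad}U$.

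**Part 1.** Start with $R=Q=k$ and $N=\{0,1,\dots,n,\infty\}$, where sums exceeding $n$ equal $\infty$. Let $v(Q)=1$. Use Proposition 5.1 to make $Q^{n+1}\cong Q^{n+2}$.

We maintain the condition that $a=nv(Q)$ has finite length. Exchange tasks preserve it by Lemma 6.3(a).

For each nonzero idempotent $e\in U_m$ we have the following task. In the current monoid, the set $\{y:y\not\le a\}$ is closed under adding arbitrary elements. It contains $a+v(Q)$, since $a$ has finite length, and it does not contain $0$. Collapse this set to a single absorbing element $\infty$. The quotient is conical, nonzero elements stay nonzero, and the decompositions of $a$ are unchanged. For $t$ larger than the length of $a$, we now have
$$v\bigl((eQ)^t\bigr)=\infty=v\bigl((eQ)^t\oplus Q\bigr).$$
Adjoin an isomorphism between these modules by Proposition 5.1. Then $e$ generates the unit ideal.

Suppose that $nu+y=nu$ in $V(U)$. This equation holds at some stage, where it gives $a+v(y)=a$. Since $a$ has finite length, $v(y)=0$, and so $y=0$. Hence $M_n(U)$ is directly finite.

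By construction $(n+1)u=(n+2)u$. The distinct elements $nu$ and $(n+1)u$ therefore violate separativity.

**Part 2.** Put $\tau=s-1$. Start with $R=k^3$, with indecomposable projectives $Q,B,B'$, and with the identity weight on $\mathbb N^3$. Writing $\rho(P)$ for $\rho v(P)$, take the gauge
$$\rho(Q)=1,\qquad\rho(B)=\tfrac12,\qquad\rho(B')=\tau-\tfrac12 .$$
We maintain compatible gauges and the condition $v(B)\not\le v(B')$. Exchange tasks preserve both, by Proposition 6.1 and Lemma 6.3(b).

At the start, and after every exchange task, replace $N$ by its truncation
$$\{y\in N:\rho(y)<\tau\}\ \sqcup\ [\tau,\infty).$$
On the real interval the gauge is the identity. A sum is computed in $N$ if its total gauge is less than $\tau$, and otherwise it equals its total gauge. The truncation is a conical monoid with a gauge, and it receives a gauge-preserving homomorphism from $N$. The condition $v(B)\not\le v(B')$ survives because $\rho(B')<\tau$.

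With a truncated monoid, two operations are available without changing $N$.

- Any two projectives of equal gauge at least $\tau$ can be made isomorphic, by Proposition 5.1.
- Any projective $X$ can be made a summand of a power of any nonzero projective $P$. Choose $t$ with $z=t\rho(P)-\rho(X)\ge\tau$. Add a new projective $Z$ of weight $z$, and make $P^t\cong X\oplus Z$.

First make $B\oplus B'$ a summand of a power of $Q$. Choose $U_0$ so that $B,B'$ are represented by classes $b,b'\in V(U_0)$. In addition to the exchange tasks, perform the following tasks for every $m$:

- for each nonzero idempotent $e\in U_m$, make $Q$ a summand of a power of $eQ$;
- for each pair of idempotent matrices over $U_m$ of equal gauge at least $\tau$, make them equivalent.

In the limit, $\rho:V(U)\to\mathbb R$ is positive on nonzero elements, so $U$ is stably finite. Elements of $V(U)$ of equal gauge at least $\tau$ are equal, and $b\not\le b'$.

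If $su+y=u+z$, then $\rho(z)=\tau+\rho(y)$, so $z=\tau u+y$. Thus (4) holds for $t=s$, with $d=\tau u$. On the other hand,
$$\tau u+b=u+b',$$
since both sides have gauge $\tau+\frac12$. As $b\not\le b'$, condition (4) fails for $t=s-1$. The stable rank is therefore exactly $s$.

Finally, $a=(\tau-1)u+b$ is different from $b'$. The elements $2a$, $a+b'$ and $2b'$ all have gauge $2\tau-1\ge\tau$, so they are equal. Hence $U$ is not separative. ∎
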